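\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\N{\mathbb{N}}
\def\Z{\mathbb{Z}}
\def\F{\mathcal{F}}
\def\U{\mathcal{U}}
\def\eps{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[Furstenberg Sets on Manifolds]{Furstenberg Sets on Manifolds and Nonlinear Projections in Higher Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the sharp $(s,t)$-Furstenberg set bound for transversal families of curved submanifolds of $\R^d$, in every dimension and codimension. For curved families the sharp bound was known only in the plane. In particular, suppose that a subset $E$ of a Riemannian manifold meets each geodesic of a $t$-dimensional family in a set of dimension at least $s>0$. If $t=2m+\tau$ with $m$ an integer and $0<\tau\le 2$, then
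\begin{equation*}
\dim_H(E)\ge s+m+\min\{\tau,\tfrac{s+\tau}{2},1\}.
\end{equation*}

We also obtain the sharp exceptional set estimate for the real-valued generalized projections of Peres and Schlag, with any number of parameters.
\end{abstract}
\maketitle

\section{Introduction}
In this paper we solve the Furstenberg set problem for transversal families of curved submanifolds. The question is the following. Let $\F$ be a $t$-dimensional family of maps $f\colon[0,1]^k\to\R^l$, and let $E\subseteq\R^{k+l}$ meet the graph of each $f\in\F$ in a set of dimension at least $s$. How small can the dimension of $E$ be?

Some hypothesis must prevent different graphs from running together. Fix $0<\alpha\le1$, and write $J_xf=(f(x),Df(x))$. We call $\F\subseteq C^{1,\alpha}([0,1]^k,\R^l)$ \emph{transversal} if there is a constant $C$ such that
\begin{equation}\label{eq:trans}
\|f-g\|_{C^{1,\alpha}}\le C\,|J_xf-J_xg|\qquad\text{for all }f,g\in\F,\ x\in[0,1]^k.
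\end{equation}
This is the higher dimensional form of the condition used by Orponen, Py\"or\"al\"a and Yi \cite{OPY} in the plane. Each $J_x$ is then a bi-Lipschitz embedding of $\F$ into $\R^{l(k+1)}$, and $\dim_H(\F)$ is the dimension of the image.

For $s\in(0,k]$ and $t\in[0,l(k+1)]$ we define $\gamma(s,t)$ as follows. Write $s=j+\sigma$, where $j$ is an integer and $0<\sigma\le1$. If $t\le(k-j-1)l$, put $\gamma(s,t)=0$. Otherwise write
\begin{equation}\label{eq:t}
t=(k-j-1)l+(j+2)m+\tau,\qquad m\in\{0,\dots,l-1\},\quad 0<\tau\le j+2,
\end{equation}
and put
\begin{equation}\label{eq:gamma}
\gamma(s,t)=m+\phi(\sigma,\tau),\qquad\text{where}\quad \phi(\sigma,\tau):=\min\{\tau,\tfrac{\sigma+\tau}{2},1\}.
\end{equation}

\begin{theorem}\label{thm:main}
Let $k,l\ge1$ and $s\in(0,k]$, and let $\F$ be a non-empty transversal family with $\dim_H(\F)\ge t$. If $E\subseteq\R^{k+l}$ meets the graph of every $f\in\F$ in a set of Hausdorff dimension at least $s$, then
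\begin{equation*}
\dim_H(E)\ge s+\gamma(s,t).
\end{equation*}
This bound is best possible for all $k$, $l$, $s$ and $t$.
\end{theorem}

For lines in the plane, this is the theorem of Ren and Wang \cite{RW}, which followed the work of Orponen and Shmerkin \cite{OS}. It was extended to transversal families of $C^2$ plane curves in \cite{OPY}. In higher dimensions the problem has mostly been studied for affine subspaces \cite{DOV,Hera,HKM,Nie}. The exponent \eqref{eq:gamma} is due to Gan \cite{Gan}, who showed that for affine subspaces over prime fields it follows from the planar case. Cs\"ornyei and Stull \cite{CS26} proved it for affine hyperplanes in $\R^d$ when $s>d-2$. Stronger bounds hold under an additional non-concentration hypothesis \cite{CSWZ}. To our knowledge, the sharp bound for general transversal families was not known in any dimension $k+l\ge3$.

Higher dimensional problems about affine subspaces are reduced to the plane in \cite{CCLLMS,CS26,Gan} by taking generic slices and projections. A curved family cannot be treated in this way, because these operations destroy \eqref{eq:trans}. For instance, the plane sections of unit spheres are circles of varying radii, and these can be tangent without being close.

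We use the reduction only inside thin boxes, over ranges of scales so short that the graphs look affine. Each box gives one inequality, relating the growth of the complexity of the position $x$ at a scale $2^{-un}$, of the slope $Df(x)$ at a scale $2^{-vn}$, and of the height $f(x)$ at the scale $2^{-(u+v)n}$. We prove the affine estimate behind this in Sections \ref{sec:slicing} and \ref{sec:affine}. Since the exponents $u$ and $v$ add, these inequalities together say that one set of scales contains the sum of two others. In Section \ref{sec:sums} we bound such sums by a weighted version of Mann's $\alpha+\beta$ theorem \cite{Mann}. In Section \ref{sec:proof} we show that this recovers the full exponent \eqref{eq:gamma}.

\medskip
Our first application is to geodesics. We say that a family of geodesic segments has dimension $t$ if their unit tangent vectors form a set of Hausdorff dimension $t+1$ in the unit tangent bundle.

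\begin{theorem}\label{thm:geodesics}
Let $\mathcal M$ be a smooth Riemannian manifold of dimension $d\ge2$, and let $s\in(0,1]$. Let $\Gamma$ be a family of geodesic segments of dimension $t=2m+\tau$, where $m\ge0$ is an integer and $0<\tau\le2$. If $E\subseteq\mathcal M$ meets every member of $\Gamma$ in a set of dimension at least $s$, then
\begin{equation*}
\dim_H(E)\ge s+m+\min\{\tau,\tfrac{s+\tau}{2},1\}.
\end{equation*}
\end{theorem}
The bound is attained in constant curvature, so no metric has smaller Furstenberg sets than the Euclidean one. This is in contrast with Nikodym sets, which can be much smaller in variable curvature \cite{MS}.

Our second application covers, for example, unit spheres.
\begin{theorem}\label{thm:translates}
Let $\Sigma\subseteq\R^d$ be a $C^3$ hypersurface with nowhere vanishing Gaussian curvature. Let $s=j+\sigma\in(0,d-1]$ as above, and let $X\subseteq\R^d$ satisfy $\tau:=\dim_H(X)-(d-2-j)>0$. If $\dim_H(E\cap(\Sigma+p))\ge s$ for every $p\in X$, then
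\begin{equation*}
\dim_H(E)\ge s+\min\{\tau,\tfrac{\sigma+\tau}{2},1\}.
\end{equation*}
\end{theorem}

\medskip
Our third application is to the generalized projections of Peres and Schlag \cite{PS}. Let $(X,\varrho)$ be a compact metric space. We call the maps $\Pi_x\colon X\to\R$, $x\in[0,1]^k$, \emph{transversal projections} if the functions $\Phi(x)=(\Pi_xp-\Pi_xp')/\varrho(p,p')$, for $p\neq p'$, satisfy
\begin{equation*}
\|\Phi\|_{C^{1,\alpha}}\le C\qquad\text{and}\qquad|\Phi|+|\nabla\Phi|\ge1/C
\end{equation*}
with a uniform constant $C$. If $K\subseteq X$ has dimension $t$, the estimates of \cite{PS} for smooth families bound the dimension of $\{x\mid\dim_H(\Pi_xK)<u\}$ by $\min\{k-1+u,\,k+u-t\}$. The sharp bound is known for one parameter \cite{OPY,RW}, and for linear projections \cite{CCLLMS}. We prove it in general.

\begin{theorem}\label{thm:projections}
Let $\Pi_x$ be transversal projections, and let $K\subseteq X$ be a Borel set of dimension $t$. Let $\max\{0,t-k\}<u\le\min\{t,1\}$ and $i=\lfloor t-u\rfloor$. Then
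\begin{equation}\label{eq:exceptional}
\dim_H\{x\mid\dim_H(\Pi_xK)<u\}\le k-1-i+\max\{2u-t+i,0\}.
\end{equation}
\end{theorem}

We close with a comment on sharpness. The examples in Remark \ref{rem:sharp} show that Theorems \ref{thm:main}, \ref{thm:geodesics} and \ref{thm:projections} cannot be improved in the generality in which they are stated. We do not claim that the middle term in \eqref{eq:gamma} is attained by each individual curved family, such as the unit spheres.

\section{Preliminaries}

\subsection{Normalized complexity}
We write $K^A(\cdot\mid\cdot)$ for prefix-free Kolmogorov complexity relative to an oracle $A$. For points $x,y$ of Euclidean spaces, $K^A_n(x)$ is the complexity of $2^{-n}\lfloor2^nx\rfloor$, and $K^A_{n',n}(x\mid y)$ is the complexity of $2^{-n'}\lfloor2^{n'}x\rfloor$ given $2^{-n}\lfloor2^ny\rfloor$. Put $\dim^A(x)=\liminf_nK_n^A(x)/n$. The point-to-set principle of Lutz and Lutz \cite{LL} states that every $E\subseteq\R^d$ satisfies
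\begin{equation*}
\dim_H(E)=\min_A\sup_{x\in E}\dim^A(x).
\end{equation*}
An oracle attaining the minimum is a \emph{Hausdorff oracle} for $E$.

We remove logarithmic errors by passing to a limit. Fix an oracle $A$ and a non-principal ultrafilter $\U$ on $\N$. A \emph{datum} is a sequence $X=(X_n)$ of strings of length $O(n)$. For data $X,Y,W$ put
\begin{equation*}
\kappa(X\mid W)=\lim_{\U}\frac{K^A(X_n\mid W_n)}{n},\qquad I(X:Y\mid W)=\kappa(X\mid W)-\kappa(X\mid Y,W).
\end{equation*}
Adding a condition cannot increase $\kappa$, and the symmetry of information gives
$$\kappa(X,Y\mid W)=\kappa(X\mid W)+\kappa(Y\mid X,W).$$
Thus $\kappa$ and $I$ obey the usual rules for Shannon entropy and mutual information. We say that $W$ \emph{determines} $X$ if $\kappa(X\mid W)=0$. Two data are \emph{equivalent} if each determines the other.

For $\rho\ge0$ put $\delta_\rho=2^{-\lfloor\rho n\rfloor}$. If $\xi=(\xi_n)$ is a bounded, possibly constant, sequence in $\R^d$, we write $\xi[\rho]$ for the datum $\delta_\rho\lfloor\xi_n/\delta_\rho\rfloor$. We suppress the index $n$ from now on. Any datum from which $\xi$ can be computed with error $O(\delta_\rho)$ determines $\xi[\rho]$. Also $\kappa(\xi[0])=0$, and
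\begin{equation}\label{eq:lip}
\kappa(\xi[\rho']\mid\xi[\rho])\le d(\rho'-\rho)\qquad(\rho\le\rho').
\end{equation}
In particular, all our complexities depend continuously on the precisions.

\subsection{The planar incidence bound}
The only incidence theorem we use is that of Ren and Wang \cite[Theorem 4.1]{RW}. We need it in the algorithmic form due to Cs\"ornyei and Stull (\cite[Theorem 3.5]{CS25}, or \cite[Theorem 4.2]{CS26} with $d=2$).

\begin{theorem}\label{thm:RW}
Given $a\in(0,1]$, $t\in(0,2]$ and $\eps>0$, there are $\eta>0$ and $n_0$ with the following property. Let $n\ge n_0$, let $A$ be any oracle, and let $H$ be a line through a point $y\in[0,1]^2$. If $K^A_{n'}(y)>tn'-\eta n$ and $K^A_{n',n}(H\mid y)>an'-\eta n$ for all $n'\le n$, then
\begin{equation*}
K^A_n(H)-K^A_{n,n}(H\mid y)\ge(\phi(a,t)-\eps)n.
\end{equation*}
\end{theorem}

We identify an affine map with the vector of its coefficients.

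\begin{corollary}\label{cor:RW}
Let $\lambda$ be a bounded sequence of affine functions $\R\to\R$, let $\vartheta$ be a bounded sequence of reals, and put $\pi=(\vartheta,\lambda(\vartheta))$. Let $W$ be a datum, $a\in(0,1]$ and $r>0$, and suppose that
\begin{equation}\label{eq:frostman}
\kappa(\vartheta[\rho]\mid\lambda[r],W)\ge a\rho\qquad(0\le\rho\le r).
\end{equation}
Let $t\in[0,2]$ and $0\le\rho_0\le\rho_1\le r$. If $\kappa(\lambda[\rho]\mid\lambda[\rho_0],W)\ge t(\rho-\rho_0)$ for all $\rho\in[\rho_0,\rho_1]$, then
\begin{equation*}
I(\lambda[\rho_1]:\pi[r]\mid\lambda[\rho_0],W)\ge\phi(a,t)(\rho_1-\rho_0).
\end{equation*}
\end{corollary}
\begin{proof}
We may assume that $t>0$ and $r':=\rho_1-\rho_0>0$. Put $y=(\lambda-\lambda[\rho_0])/\delta_{\rho_0}\in[0,1]^2$. The affine functions which agree with $y$ at $\vartheta$ form a line $H$ through $y$, with coordinates $(\vartheta,y(\vartheta))$. For each $n$, add $\lambda[\rho_0]$ and $W$ to the oracle. The convergence along $\U$ is uniform in $\rho$, because complexity is a Lipschitz function of the precision up to $O(\log n)$. So, for every $\eta>0$, the hypotheses of Theorem \ref{thm:RW} hold at precision $\lfloor r'n\rfloor$ for $\U$-most $n$. Hence
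$$I(y[r']:H[r']\mid\lambda[\rho_0],W)\ge\phi(a,t)r'.$$
Given $\lambda[\rho_0]$, the datum $y[r']$ is equivalent to $\lambda[\rho_1]$, and $\pi[r]$ determines $H[r']$.
\end{proof}

\subsection{Deducing the main results}
Let $\F$ be a transversal family. By the complexity of $f\in\F$ we mean that of $J_0f$. For each dyadic cube $D$ meeting $J_0\F$, fix a \emph{representative} $g_D\in\F$ with $J_0g_D\in D$. An oracle \emph{describes} $\F$ if it lists these cubes and computes $J_xg_D$ for all of them and all dyadic points $x$. Our results follow from the next theorem, which we prove in Section \ref{sec:proof}.

\begin{theorem}\label{thm:eff}
Let $A$ describe a transversal family $\F$. Let $f\in\F$, $x\in[0,1]^k$, $z=(x,f(x))$ and $s\in(0,k]$. Suppose that
\begin{itemize}
\item[(i)] $\dim^A(f)\ge t$;
\item[(ii)] $K^A_{n',n}(x\mid f)\ge sn'-o(n)$, uniformly in $n'\le n$.
\end{itemize}
Then
\begin{equation*}
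K^A_n(f)-K^A_{n,n}(f\mid z)\ge\gamma(s,t)n-o(n).
\end{equation*}
\end{theorem}

We will repeatedly use that $\gamma(s',t')\to\gamma(s,t)$ as $s'\uparrow s$ and $t'\uparrow t$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $t>0$. Let $0<s'<s$ and $0<t'<t$, and let $A$ be a Hausdorff oracle for $E$ which describes $\F$. By the point-to-set principle there is an $f\in\F$ with $\dim^A(f)>t'$. There is then an $x$ with $z=(x,f(x))\in E$ and $\dim^{A,J_0f}(x)>s'$. Theorem \ref{thm:eff} applies with $s'$ and $t'$. By the symmetry of information,
\begin{align*}
K^A_n(z)&=K^A_{n,n}(z\mid f)+K^A_n(f)-K^A_{n,n}(f\mid z)+O(\log n)\\
&\ge(s'+\gamma(s',t'))n-o(n).
\end{align*}
Hence $\dim_H(E)\ge s'+\gamma(s',t')$. Sharpness is shown in Remark \ref{rem:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geodesics}]
Fix a unit tangent vector. In suitable local coordinates, the geodesics with nearby tangent vectors are graphs of solutions of an equation $f''=\Psi(x,f,f')$ with $\Psi$ smooth. We take these graphs over a short interval, which we rescale to $[0,1]$. For two of them, Gr\"onwall's inequality and the equation give $\|f-g\|_{C^2}\le C|J_xf-J_xg|$ for every $x$. So they form a transversal family with $k=1$ and $l=d-1$. Countably many such families $\F_i$ suffice for every unit vector to be tangent to one of the graphs at an interior point.

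Let $0<s'<s$, and let $\F_i'$ consist of those $f\in\F_i$ whose graph meets $E$ in dimension greater than $s'$. Each segment in $\Gamma$ is covered by countably many of our graphs, so it lies on the same geodesic as a member of some $\F_i'$. The unit tangent vectors of $\Gamma$ are therefore covered by the images of subsets of the sets $\F_i'\times\R$ under the geodesic flow, which is locally Lipschitz. Thus $\sup_i\dim_H(\F_i')\ge t$, and we apply Theorem \ref{thm:main} to the families $\F_i'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:translates}]
At the cost of an arbitrarily small loss in $s$ and $\tau$, countable stability lets us assume that $X$ has small diameter and that $\Sigma$ is a small piece of the graph of a $C^3$ function $\psi$ with invertible Hessian. The translates are then contained in the graphs of $f_p(x)=\psi(x-p')+p_d$ over a common small cube, where $p=(p',p_d)$. We have $\|f_p-f_{\tilde p}\|_{C^2}\le C|p-\tilde p|$. By the inverse function theorem, $p\mapsto J_xf_p$ is bi-Lipschitz, uniformly in $x$. So Theorem \ref{thm:main} applies with $k=d-1$ and $l=1$.
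\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:projections}]
Subtracting $\Pi_xp_0$ for a fixed $p_0$, we may assume that the functions $f_p(x)=\Pi_xp$ form a transversal family $\F$. The bi-Lipschitz map $p\mapsto J_0f_p$ identifies $X$ with a compact subset of $\R^{k+1}$.

Suppose that \eqref{eq:exceptional} fails. Put $\tau=t-i\in[u,u+1)$, and note that $2u-\tau\le1$. We can choose $\sigma\in(0,1]$ with $\sigma\ge2u-\tau$ such that the exceptional set has dimension greater than $s:=k-1-i+\sigma$. Then $\gamma(s,t)=\phi(\sigma,\tau)\ge u$. Choose $u'<u$ such that $\{x\mid\dim_H(\Pi_xK)<u'\}$ still has dimension greater than $s$. Then choose $t'<t$ with $\gamma(s,t')>u'$.

Let $\mu$ be a $t'$-Frostman probability measure on a compact set $K'\subseteq K$. Take an oracle $A$ which describes $\F$, computes $\mu$ and $\Pi$, and makes $K'$ computably compact. Pick $x$ with $\dim_H(\Pi_xK)<u'$ and $\dim^A(x)>s$.

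Let $D_n(p)$ be the dyadic cube of side $2^{-n}$ containing $p$. For $\mu$-almost every $p$, both $K^A_n(p)$ and $K^{A,x}_n(p)$ equal $-\log_2\mu(D_n(p))+O(\log n)$. The upper bound is Shannon--Fano coding, and the lower bound follows from Kraft's inequality and the Borel--Cantelli lemma. Fix such a $p\in K'$. Then $\dim^A(p)\ge t'$, and the symmetry of information gives $K^A_{n',n}(x\mid p)\ge K^A_{n'}(x)-O(\log n)$ for $n'\le n$. By Theorem \ref{thm:eff}, with $z=(x,\Pi_xp)$,
\begin{equation*}
K^{A,x}_n(\Pi_xp)\ge K^{A,x}_n(p)-K^A_{n,n}(p\mid z)-O(\log n)\ge\gamma(s,t')n-o(n).
\end{equation*}
The set $\Pi_xK'$ is computably compact relative to $(A,x)$, so $(A,x)$ is a Hausdorff oracle for it \cite{Hit}. Hence $\dim_H(\Pi_xK)\ge\gamma(s,t')>u'$, a contradiction.
\end{proof}

\begin{remark}\label{rem:sharp}
The extremal examples are the products used in \cite{Gan}. Suppose first that \eqref{eq:t} holds with $\tau\le2$. Take a $\tau$-dimensional set $\mathcal L$ of affine functions on $[0,1]$ and a planar set $E_0$ of dimension $\sigma+\phi(\sigma,\tau)$ which meets each of their graphs in dimension at least $\sigma$ (see \cite{RW,Wolff}). Let $\F$ consist of the affine maps whose restriction to $[0,1]^{j+1}\times\{0\}$ has the form $(f_1,\dots,f_m,\lambda(x_{j+1}),0,\dots,0)$ with $\lambda\in\mathcal L$. Then $\dim_H(\F)=t$. After a permutation of the coordinates, we can take $E=\R^j\times\R^m\times E_0\times\{0\}$, which has dimension $s+\gamma(s,t)$.

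In the remaining cases $\gamma=\gamma(s,t)$ is an integer. We take all affine maps sending $\R^{j+1}\times\{0\}$ into $\R^\gamma\times\{0\}$, and let $E$ be the product of an $s$-dimensional subset of $[0,1]^{j+1}$ with $\R^\gamma$.

In constant curvature there are coordinates in which geodesics are straight, so these examples also apply to Theorem \ref{thm:geodesics}. For Theorem \ref{thm:projections}, take $\Pi_xp=p_0+\sum_\nu x_\nu p_\nu$ and $K=K_0\times\{0\}^{k-1-i}\times[0,1]^i$. Here $K_0$ is a planar set of dimension $t-i$ whose exceptional set is non-empty and has dimension arbitrarily close to $\max\{2u-t+i,0\}$ (see \cite{CCLLMS,KM}).
\end{remark}

\section{Generic slicings and projections}\label{sec:slicing}

In this section we record what Marstrand's projection and slicing theorems say about $\kappa$. Let $R$ be a random matrix, uniformly distributed in $[0,1]^{k\times k}$. We write $\kappa^R$ for $\kappa$ with the digits of $R$ added to the oracle.

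By the coding theorem, $\int2^{-K^{A,R}(X_n\mid W_n)}\,dR=O(2^{-K^A(X_n\mid W_n)})$. Markov's inequality and the Borel--Cantelli lemma then show that, for any fixed data $X$ and $W$,
\begin{equation}\label{eq:noinfo}
\kappa^R(X\mid W)=\kappa(X\mid W)\qquad\text{for almost every }R.
\end{equation}
By continuity, \eqref{eq:noinfo} holds simultaneously for all truncations of finitely many given sequences.

The minimum in the next lemma is a form of the dimension profile of Falconer and Howroyd \cite{FH}. The proof is an enumeration argument of the kind used in \cite{CS26,LS}.

\begin{lemma}\label{lem:profile}
Let $\xi$ be a bounded sequence in $\R^k$, let $W$ be a datum, and let $r>0$. For almost every $R$, the coordinates of $\theta=R\xi$ satisfy
\begin{equation*}
\kappa^R(\theta_1[\rho_1],\dots,\theta_k[\rho_k]\mid W)\ge\min_{0\le\rho\le r}\Big\{\kappa(\xi[\rho]\mid W)+\sum_{i}(\rho_i-\rho)_+\Big\}
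\end{equation*}
for all $\rho_1,\dots,\rho_k\in[0,r]$.
\end{lemma}
\begin{proof}
By continuity it is enough to treat fixed $\rho_1,\dots,\rho_k$. Put $\Theta=(\theta_i[\rho_i])_{i\le k}$ and
$$H(\rho)=\kappa(\xi[r]\mid\xi[\rho],W),\qquad H^*=\max_{0\le\rho\le r}\Big\{H(\rho)-\sum_i(\rho_i-\rho)_+\Big\}.$$
By \eqref{eq:noinfo} and the chain rule, it suffices to show that $\kappa^R(\xi[r]\mid\Theta,W)\le H^*$ for almost every $R$.

Let $\eps>0$ with $r/\eps\in\N$. Fix a cube, of diameter $C_0$ say, which contains $\xi[r]$ for all $n$. Let $\mathcal S_n$ be the set of points $\xi'\in\delta_r\Z^k$ in this cube such that
$$K^A(\xi'\mid\xi'[\rho],W)\le K^A(\xi[r]\mid\xi[\rho],W)\qquad\text{for }\rho=0,\eps,2\eps,\dots,r.$$
This set contains $\xi[r]$, and it can be enumerated from $W$ and $O(\log n)$ further bits. For all $n$ in some set $U\in\U$, and for each of these $\rho$, a dyadic cube of side $\delta_\rho$ contains at most $2^{(H(\rho)+\eps)n}$ points of $\mathcal S_n$.

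Call $\xi'\in\mathcal S_n$ \emph{compatible} if $|(R\xi')_i-\theta_i[\rho_i]|<(k+2)\delta_{\rho_i}$ for all $i$. The point $\xi[r]$ is compatible. Sort the points $\xi'$ by the largest $\rho\in\{0,\eps,\dots,r\}$ with $|\xi'-\xi[r]|\le C_0\delta_\rho$. For $n\in U$, the class of $\rho$ has $O(2^{(H(\rho)+\eps)n})$ points. If $\rho<r$, each of them satisfies $|\xi'-\xi[r]|>C_0\delta_{\rho+\eps}$. Since the rows of $R$ are independent, such a point is compatible with probability
$$O\big(2^{-n\sum_i(\rho_i-\rho-\eps)_+}\big).$$
This bound is trivial for $\rho=r$. So the expected number of compatible points is $O(2^{(H^*+(k+1)\eps)n})$.

By the Borel--Cantelli lemma, for almost every $R$ there are at most $2^{(H^*+(k+2)\eps)n}$ compatible points for all large $n\in U$. We describe $\xi[r]$ by its position in their enumeration, and let $\eps\to0$.
\end{proof}

We write $\theta_{<i}=(\theta_1,\dots,\theta_{i-1})$, and for $a\ge0$ we put
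\begin{equation}\label{eq:layers}
a_i=\min\{1,(a-i+1)_+\}.
\end{equation}
Note that $a=a_1+\dots+a_k$ if $a\le k$.

\begin{corollary}\label{cor:slices}
In the setting of Lemma \ref{lem:profile}, the following hold for almost every $R$.
\begin{itemize}
\item[(a)] Suppose that $\kappa(\xi[\rho]\mid W)\ge a\rho$ for all $\rho\le r$. Then, for all $i$ and $\rho\le r$,
$$\kappa^R(\theta_i[\rho]\mid\theta_{<i}[r],W)\ge a_i\rho.$$
\item[(b)] Suppose that $\kappa(\xi[r]\mid\xi[\rho],W)\le p(r-\rho)+\eta$ for all $\rho\le r$. Then, for all $i>p$ and $\rho\le r$,
$$\kappa^R(\theta_i[r]\mid\theta_i[\rho],\theta_{<i}[r],W)\le p_i(r-\rho)+\eta.$$
\end{itemize}
\end{corollary}
\begin{proof}
By Lemma \ref{lem:profile}, there is a $\rho'\in[0,r]$ with
\begin{equation}\label{eq:mixed}
\kappa^R(\theta_{<i}[r],\theta_i[\rho]\mid W)\ge\kappa(\xi[\rho']\mid W)+(i-1)(r-\rho')+(\rho-\rho')_+.
\end{equation}
In (a) we may assume that $a>i-1$. The right side of \eqref{eq:mixed} is then at least $(i-1)r+a_i\rho$, and we subtract $\kappa^R(\theta_{<i}[r]\mid W)\le(i-1)r$.

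In (b) we subtract \eqref{eq:mixed} from the inequality $\kappa^R(\theta_{<i}[r],\theta_i[r]\mid W)\le\kappa(\xi[r]\mid W)$. This gives the upper bound $(p-i+1)(r-\rho')-(\rho-\rho')_++\eta$. Since $p-i+1\le p_i<1$, it is at most $p_i(r-\rho)+\eta$.
\end{proof}

\section{Incidence bounds for affine maps}\label{sec:affine}

We now bound the complexity of an affine map, given a point on its graph. We begin in the plane. The following lemma is close in spirit to the $ABC$ sum-product theorem of \cite{OS}.

\begin{lemma}\label{lem:planar}
Let $\lambda,\vartheta,\pi,W,a,r$ be as in Corollary \ref{cor:RW}, so that \eqref{eq:frostman} holds. Let $0\le p<1$, $0<\eps\le1-p$ and $\eta\ge0$. If
$$I(\lambda[r]:\pi[r]\mid\lambda[\rho],W)\le p(r-\rho)+\eta\qquad(0\le\rho\le r),$$
then
$$\kappa(\lambda[r]\mid\pi[r],W)\le\big((p-a)_++2\eps\big)r+2\eta/\eps.$$
\end{lemma}
\begin{proof}
Put $p'=p+\eps$ and $t^*=p'+(p'-a)_+$, so that $\phi(a,t^*)=p'$. Since $t-\phi(a,t)$ is non-decreasing in $t$, it is at most $(p'-a)_+$ for $t\le t^*$.

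Choose $0=t_0<\dots<t_N=t^*$ with gaps at most $\eps$. Let $\rho_i$ minimize $\kappa(\lambda[\rho]\mid W)-t_i\rho$ on $[0,r]$, with $\rho_0=0$. Then $\rho_0\le\dots\le\rho_N$, and
\begin{align*}
\kappa(\lambda[\rho]\mid\lambda[\rho_i],W)&\ge t_i(\rho-\rho_i)\qquad(\rho_i\le\rho\le r),\\
\kappa(\lambda[\rho_{i+1}]\mid\lambda[\rho_i],W)&\le t_{i+1}(\rho_{i+1}-\rho_i).
\end{align*}
Corollary \ref{cor:RW} on $[\rho_i,\rho_{i+1}]$ gives
\begin{align*}
\kappa(\lambda[\rho_{i+1}]\mid\lambda[\rho_i],\pi[r],W)&\le(t_{i+1}-\phi(a,t_i))(\rho_{i+1}-\rho_i)\\
&\le((p-a)_++2\eps)(\rho_{i+1}-\rho_i).
\end{align*}
On $[\rho_N,r]$ it gives $p'(r-\rho_N)\le p(r-\rho_N)+\eta$. Hence $r-\rho_N\le\eta/\eps$, and $\kappa(\lambda[r]\mid\lambda[\rho_N])\le2\eta/\eps$ by \eqref{eq:lip}. We add these estimates.
\end{proof}

In higher dimensions we estimate each column of the matrix separately, because in Section \ref{sec:proof} different columns will be controlled by different boxes. For $b\in[0,1]$ and $h\ge0$, define
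\begin{equation*}
b*h=\begin{cases}\min\{\lceil h\rceil,\,h+b\}&\text{if }b>0,\\0&\text{if }b=0.\end{cases}
\end{equation*}

\begin{proposition}\label{prop:affine}
Let $\ell$ be a bounded sequence of affine maps $\R^k\to\R^l$ with linear part $M$. Let $\xi$ be a bounded sequence in $\R^k$, put $Y=\ell(\xi)$, and let $B$ be a datum. Let $a\in[0,k]$, $p\in[0,l]$, $r>0$, $\eta\ge0$ and $0<\eps\le\lfloor p\rfloor+1-p$. Suppose that, for all $\rho\in[0,r]$,
\begin{itemize}
\item[(i)] $\kappa(\xi[\rho]\mid\ell[r],B)\ge a\rho$;
\item[(ii)] $I(\xi[r]:\ell[r]\mid B)\le\eta$;
\item[(iii)] $\kappa(Y[r]\mid Y[\rho],\xi[r],B)\le p(r-\rho)+\eta$.
\end{itemize}
Then, for almost every $R$, the columns $M^1,\dots,M^k$ of $MR^{-1}$ satisfy
\begin{multline*}
\kappa^R(M^i[r]\mid M^{i+1}[r],\dots,M^k[r],\xi[r],Y[r],B)\\
\le\big(l-a_i*(l-p)+2l\eps\big)r+4l\eta/\eps.
\end{multline*}
\end{proposition}
\begin{proof}
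Take a typical $R$, and then a typical $l\times l$ matrix $R'$. We add both to the oracle and drop them from the notation. By \eqref{eq:noinfo}, this changes neither the hypotheses nor the quantity to be bounded. Put $\theta=R\xi$, $\ell'=R'\circ\ell\circ R^{-1}$ and $Y'=R'Y=\ell'(\theta)$. Let $M'=R'MR^{-1}$. The truncations of $\theta$, $\ell'$, $Y'$ and the $i$th column of $M'$ are equivalent to those of $\xi$, $\ell$, $Y$ and $M^i$, respectively.

Fix $i$. By \eqref{eq:lip} we may assume that $a_i>0$. For a row index $\nu$ with $p<\nu\le l$, define
\begin{gather*}
\lambda(\zeta)=\ell'_\nu(\theta_{<i},\zeta,0,\dots,0),\qquad\pi=(\theta_i,\lambda(\theta_i)),\\
W=\big(B,\ \theta_{<i}[r],\ \ell'_{<\nu}[r],\ (M'_{\nu i'}[r])_{i'>i}\big).
\end{gather*}
Then $\lambda$ has slope $M'_{\nu i}$, and
\begin{equation}\label{eq:row}
Y'_\nu=\lambda(\theta_i)+\sum_{i'>i}M'_{\nu i'}\theta_{i'}.
\end{equation}

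We check the hypotheses of Lemma \ref{lem:planar}. Both $\lambda[r]$ and $W$ are determined by $(\ell[r],\theta_{<i}[r],B)$. So (i) and Corollary \ref{cor:slices}(a) give $\kappa(\theta_i[\rho]\mid\lambda[r],W)\ge a_i\rho$. For the same reason, (ii) and the chain rule give
\begin{equation}\label{eq:indep}
I(\ell[r]:\theta[r]\mid\lambda[\rho],W)\le I(\ell[r]:\theta[r]\mid\theta_{<i}[r],B)\le\eta.
\end{equation}
By \eqref{eq:row}, the data $\theta[r]$, $Y'_\nu[r]$ and $W$ determine $\pi[r]$. Similarly $\theta[r]$, $\lambda[\rho]$ and $W$ determine $Y'_\nu[\rho]$ and $Y'_{<\nu}[r]$. Using \eqref{eq:indep}, and then (iii) and Corollary \ref{cor:slices}(b) for $Y$, we get
\begin{align*}
I(\lambda[r]:\pi[r]\mid\lambda[\rho],W)&\le I(\ell[r]:\theta[r],Y'_\nu[r]\mid\lambda[\rho],W)\\
&\le\eta+\kappa(Y'_\nu[r]\mid Y'_\nu[\rho],Y'_{<\nu}[r],\xi[r],B)\\
&\le p_\nu(r-\rho)+2\eta.
\end{align*}
Since $p_\nu\le p-\lfloor p\rfloor$, Lemma \ref{lem:planar} applies.

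The data $\xi[r]$, $Y[r]$ and $B$, together with the first $\nu-1$ rows of $M'[r]$ and its entries $(\nu,i')$ with $i'>i$, determine $W$ and $\pi[r]$. However, we are not allowed to condition on the first $i-1$ columns. We therefore replace $\ell'_{<\nu}$ in the definition of $W$ by its restriction to the slice on which the first $i-1$ coordinates equal $\theta_{<i}$. The argument above is unchanged: the new $W$ is still determined by $(\ell[r],\theta_{<i}[r],B)$, and together with $\theta[r]$ it still determines $Y'_{<\nu}[r]$. The restriction takes the value $Y'_{<\nu}$ at $\theta$, and its linear part involves only the columns $i'\ge i$. So, writing $V=(M^{i+1}[r],\dots,M^k[r],\xi[r],Y[r],B)$, the data $V$ and $(M'_{\nu'i}[r])_{\nu'<\nu}$ determine the new $W$ and $\pi[r]$. Lemma \ref{lem:planar} gives
\begin{equation*}
\kappa\big(M'_{\nu i}[r]\mid(M'_{\nu'i}[r])_{\nu'<\nu},V\big)\le\big((p_\nu-a_i)_++2\eps\big)r+4\eta/\eps.
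\end{equation*}
For $\nu\le p$ we bound the left side by $r$. We sum over $\nu$, and note that
\[
\lfloor p\rfloor+\sum_{\nu>p}(p_\nu-a_i)_+=\max\{\lfloor p\rfloor,\,p-a_i\}=l-a_i*(l-p).\qedhere
\]
\end{proof}

\section{Sums of scales}\label{sec:sums}

This section concerns functions of one real variable. All of them are non-negative, bounded and measurable on an interval $[0,L]$. We call $h$ \emph{$q$-Frostman} if $\int_0^zh\ge qz$ for every $z\in[0,L]$.

For indicator functions, this is a lower bound on the Schnirelmann density. In that case the next lemma gives the continuous form of Mann's theorem \cite{Macbeath,Mann}.

\begin{lemma}\label{lem:mann}
Let $h$ be $q$-Frostman, where $q>0$, and put $N=\lceil q\rceil$. Let $b$ take values in $[0,1]$, and suppose that
\begin{equation}\label{eq:sum}
c(x+z)\ge b(x)*h(z)\qquad\text{for almost all }x,z\ge0\text{ with }x+z\le L.
\end{equation}
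Then $c\ge b$ almost everywhere. If, in addition, $\int_0^xb>0$ for all $x>0$, then there is a $y\in[0,L]$ such that
\begin{equation}\label{eq:mann}
\int_0^Lc\ge\int_0^yb+qy+N(L-y).
\end{equation}
\end{lemma}
\begin{proof}
Let $\mathcal B$ and $\mathcal G$ be the closed supports of Lebesgue measure restricted to $\{b>0\}$ and to $\{c<N\}$, respectively. We first derive three consequences of \eqref{eq:sum}.
\begin{itemize}
\item[(1)] If $u\in\mathcal B$, then $c(x)\ge h(x-u)$ for almost every $x>u$.
\item[(2)] If $v\in\mathcal G$, then $b(x)+h(v-x)\le N$ for almost every $x<v$ with $b(x)>0$.
\item[(3)] $c\ge\min\{N,b+q\}$ almost everywhere on $\{b>0\}$.
\end{itemize}
For $b>0$ we have $b*h\ge h$, and $b*h<N$ implies $b+h\le N$. So (1) holds for almost every $u\in\{b>0\}$, and (2) holds for almost every $v\in\{c<N\}$. Both extend to the supports, because translation is continuous in $L^1$. For (3), the Frostman condition gives arbitrarily small $z>0$ such that $h(z)\ge q$ and \eqref{eq:sum} holds for almost every $x$. We let $z\to0$ and use the continuity of translation again. In particular, $c\ge b$ almost everywhere.

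Now assume the additional hypothesis, which says that $0\in\mathcal B$. If $\mathcal G$ is empty, take $y=0$. Otherwise take $y=\max\mathcal G$. Since $c\ge N$ almost everywhere on $[y,L]$, it remains to prove that
\begin{equation}\label{eq:goal}
\int_0^y(c-b-q)\ge0.
\end{equation}

\textbf{The set $\mathcal B\cap\mathcal G$.} By (1), we have $\int_u^{u+z}c\ge qz$ for $u\in\mathcal B$, so $c\ge q$ almost everywhere on $\mathcal B$. Next, let $v\in\mathcal G$ be a density point of $\{b>0\}$ and a Lebesgue point of $b$. Averaging (2) over $x\in[v-z,v]$ and letting $z\to0$ gives $b(v)+q\le N$. Together with (3), these two facts show that $c\ge b+q$ almost everywhere on $\mathcal B\cap\mathcal G$.

\textbf{Blocks.} Call $[u,w]$ a \emph{block} if $u\in\mathcal B$ and there is a $v\in[u,w]\cap\mathcal G$ such that $(u,v)$ misses $\mathcal G$ and $(v,w)$ misses $\mathcal B$. Almost everywhere on $(u,v)$ we have $c\ge N$. So, by (2) and (1),
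\begin{align*}
c(x)-b(x)&=(N-b(x))+(c(x)-N)\\
&\ge\min\{N,h(v-x)\}+(h(x-u)-N)_+.
\end{align*}
The integral of the last expression over $(u,v)$ is $\int_0^{v-u}h$. Almost everywhere on $(v,w)$ we have $b=0$ and $c(x)\ge h(x-u)$. Hence every block satisfies
$$\int_u^w(c-b)\ge\int_0^{w-u}h\ge q(w-u).$$

\textbf{The partition.} Let $(x_0,x_1)$ be a component of $(0,y)\setminus(\mathcal B\cap\mathcal G)$. Then $x_0\in\mathcal B$ and $x_1\in\mathcal G$. Color a point $x\in(x_0,x_1)$ black if the largest point of $(\mathcal B\cup\mathcal G)\cap[x_0,x]$ lies in $\mathcal B$, and white otherwise. The closed sets $\mathcal B$ and $\mathcal G$ are disjoint in $(x_0,x_1)$, so the color changes only finitely often on each compact subinterval.

A maximal black interval begins in $\mathcal B$, ends in $\mathcal G$, and has no interior point in $\mathcal G$. A white interval contains no point of $\mathcal B$. So each maximal black interval forms a block together with the white interval that follows it, if there is one. A maximal white interval which does not follow a black one begins at $x_0$. In that case $x_0\in\mathcal G$, and the interval is a block with $u=v=x_0$.

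Thus, up to countably many points, each component is a union of countably many non-overlapping blocks. This proves \eqref{eq:goal}.
\end{proof}

We will apply the lemma to each of the layers \eqref{eq:layers} of a function $a$. The layers themselves need not be Frostman.

\begin{proposition}\label{prop:sums}
Let $a\colon[0,L]\to[0,k]$ be $s$-Frostman, where $s=j+\sigma$ with $j\ge0$ an integer and $0<\sigma\le1$. Let $h$ be $q$-Frostman, where $q>0$, and put $N=\lceil q\rceil$. If $c_i(x+z)\ge a_i(x)*h(z)$ almost everywhere for $i=1,\dots,k$, then
\begin{equation*}
\sum_{i=1}^k\int_0^Lc_i\ge\big((j+1)N-(N-q-\sigma)_+\big)L.
\end{equation*}
\end{proposition}
\begin{proof}
Let $i\le j+1$. Since $s>j$, we have $\int_0^xa_i>0$ for all $x>0$. By \eqref{eq:mann} there is a $y_i$ with
$$\int_0^Lc_i\ge NL-\int_0^{y_i}(N-q-a_i).$$
Let $y=y_{i_0}$ be the largest of these $j+1$ numbers. For $i\ne i_0$ we use $N-q<1$ and $a_i\le1$ to bound the last integral by $\int_0^y(1-a_i)$. For $i>j+1$ we use $\int_0^Lc_i\ge\int_0^ya_i$. Summing over $i$, we obtain
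\begin{align*}
\sum_i\int_0^Lc_i&\ge(j+1)NL-(j+N-q)y+\int_0^ya\\
&\ge(j+1)NL-(N-q-\sigma)y.\qedhere
\end{align*}
\end{proof}

\section{Algorithmic dimension of points on curved graphs}\label{sec:proof}

We now prove Theorem \ref{thm:eff}. Fix $A$, $f$, $x$ and $z$ as in its statement, and an arbitrary non-principal ultrafilter. We write $f[v]$ for $(J_0f)[v]$, and put
$$T(w)=\kappa(f[w]),\qquad S(u)=\kappa(x[u]\mid f[1]).$$
The hypotheses give $T(w)\ge tw$ and $S(u)\ge su$ on $[0,1]$. Since the ultrafilter is arbitrary, it suffices to show that
\begin{equation}\label{eq:target}
T(1)-\kappa(f[1]\mid z[1])\ge\gamma(s,t).
\end{equation}

\subsection{Position, slope and height}
For $u,v\ge0$ and $0\le w\le u+v$, define
\begin{equation*}
Z(u,v,w)=\big(x[u],\ f[v],\ f(x[u])[w]\big),\qquad F(u,v,w)=\kappa(Z(u,v,w)).
\end{equation*}
Here $f(x[u])$ is the value of $f$ at the dyadic point $x[u]$. A three-parameter function of this kind was used by Cohen, Pohoata and Zakharov \cite{CPZ} for points and lines in the plane.

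Let $g$ be the representative of the dyadic cube of side $\delta_v$ containing $J_0f$. It is known once $f[v]$ is known, and by \eqref{eq:trans},
\begin{equation}\label{eq:close}
\|f-g\|_{C^{1,\alpha}}=O(\delta_v).
\end{equation}

\begin{lemma}\label{lem:Z}
The following hold.
\begin{itemize}
\item[(a)] Given $x[u]$, the datum $f[v]$ is equivalent to $(J_{x[u]}f)[v]$.
\item[(b)] The pair $(Z(u,v,w),Z(u',v',w'))$ is equivalent to
$$Z(\max\{u,u'\},\max\{v,v'\},\max\{w,w'\}).$$
\item[(c)] $F$ is Lipschitz, $F(0,w,w)=T(w)$, and $Z(1,0,1)$ is equivalent to $z[1]$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{eq:close}, $J_{x[u]}f=J_{x[u]}g+O(\delta_v)$. Conversely, given $(J_{x[u]}f)[v]$, we search for a representative whose jet at $x[u]$ is within $O(\delta_v)$ of it. By \eqref{eq:trans}, its jet at $0$ is within $O(\delta_v)$ of $J_0f$. This proves (a).

If $u''\ge u$ and $w\le u+v$, then \eqref{eq:close} gives
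$$(f-g)(x[u''])=(f-g)(x[u])+O(\delta_w).$$
So, given $x[u'']$ and $f[v]$, the data $f(x[u])[w]$ and $f(x[u''])[w]$ are equivalent. Applying this to both triples, with $u''=\max\{u,u'\}$, proves (b). Together with \eqref{eq:lip}, it also shows that $F$ is Lipschitz. The other claims in (c) follow from (a) and the fact that $f$ is Lipschitz.
\end{proof}

In particular, $Z$ at a larger triple determines $Z$ at a smaller one.

\subsection{Dividing the complexity of $f$}
We split $T(w)$ into two parts. One measures the information in the slope that is not revealed by the height at precision $w$. The other controls the growth of the complexity of the height in every box. For $0\le v\le v'\le w$, put
\begin{equation*}
e_w(v,v')=\kappa\big(f[v']\mid Z(w-v,v,w)\big).
\end{equation*}
Then $0\le e_w(v,v')\le l(k+1)(v'-v)$. Moreover $e_w(v,v'')\le e_w(v,v')+e_w(v',v'')$ for $v\le v'\le v''$, because $Z(w-v,v,w)$ and $f[v']$ determine $Z(w-v',v',w)$. Define
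\begin{equation*}
\Omega(w)=\sup\sum_ie_w(v_i,v_{i+1}),\qquad P(w)=T(w)-\Omega(w),
\end{equation*}
where the supremum is over all finite partitions of $[0,w]$. Inserting a point into a partition does not decrease the sum, and increases it by at most $l(k+1)$ times the mesh. Therefore the sums converge to $\Omega(w)$ as the mesh tends to zero. The trivial partition of $[0,1]$ shows that
\begin{equation}\label{eq:P1}
P(1)\le T(1)-\kappa(f[1]\mid z[1]).
\end{equation}

\begin{lemma}\label{lem:flux}
If $0\le w\le w'\le u+v$, then
\begin{equation*}
F(u,v,w')-F(u,v,w)\le P(w')-P(w).
\end{equation*}
In particular, $P$ is non-decreasing.
\end{lemma}
\begin{proof}
For $r>0$ put
$$P_r(w)=T(w)-\sum_{1\le i\le w/r}e_w(w-ir,w-ir+r),$$
so that $P_r(w)\to P(w)$ as $r\to0$. We first consider one step, from $w$ to $w+r$. Let $N=\lfloor w/r\rfloor$ and $v_i=w+r-ir$, and define
\begin{align*}
\Delta_i&=F(ir,v_i,w+r)-F(ir,v_{i+1},w)&&(0\le i\le N),\\
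V_i&=F(ir,v_i,w+r)-F(ir,v_i,w)&&(1\le i\le N+1),\\
E_i&=e_w(v_{i+1},v_i)&&(1\le i\le N),\\
E_i'&=e_{w+r}(v_i,v_{i-1})&&(1\le i\le N+1).
\end{align*}
Then $\Delta_0=T(w+r)-T(w)$, and Lemma \ref{lem:Z}(b) gives
\begin{equation*}
\Delta_i=V_i+E_i,\qquad V_i+E_i'\le\Delta_{i-1},\qquad E'_{i+1}\le E_i.
\end{equation*}
Indeed, the first is the chain rule. In the second, the left side equals $F(ir,v_{i-1},w+r)-F(ir,v_i,w)$, which is $\Delta_{i-1}$ with the additional condition $x[ir]$. In the third, both sides are complexities of $f[v_i]$, and the condition $Z((i+1)r,v_{i+1},w+r)$ on the left determines the condition $Z(ir,v_{i+1},w)$ on the right.

The first two relations give $V_i\le\Delta_0+\sum_{i'<i}E_{i'}-\sum_{i'\le i}E'_{i'}$. Adding the non-negative terms $E_{i'}-E'_{i'+1}$ for $i\le i'\le N$, we get
\begin{equation}\label{eq:step}
V_i\le P_r(w+r)-P_r(w)\qquad(1\le i\le N+1).
\end{equation}

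Suppose that $r\le\min\{u,v\}$ and $w+2r\le u+v$. Then $i=\min\{\lfloor u/r\rfloor,N+1\}$ satisfies $i\ge1$, $ir\le u$ and $v_i\le v$. Adding conditions once more, we obtain
$$F(u,v,w+r)-F(u,v,w)\le V_i\le P_r(w+r)-P_r(w).$$
By the continuity of $F$, we may assume in the lemma that $u,v>0$ and $w<w'<u+v$. We divide $[w,w']$ into equal steps of length $r$, add the resulting inequalities, and let $r\to0$.
\end{proof}

\subsection{Linearization}
As in the method of local entropy averages \cite{HS}, we now pass to short ranges of scales, on which $f$ can be replaced by an affine map. The functions $S$ and $P$ are monotone, so they are differentiable almost everywhere. Put
$$a(u)=S'(u)\in[0,k],\qquad p(w)=\min\{P'(w),l\}.$$

Let $D_r(u,v)=\kappa(x[u+r]\mid Z(u,v,u+v))$. This function is continuous, takes values in $[0,kr]$, and is non-increasing in $v$. Therefore
$$\int_0^1\int_0^1\frac{D_r(u,v)-D_r(u,v+r)}{r}\,dv\,du\le kr.$$
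Summing over $r\in2^{-\N}$, we see that for almost every $(u,v)$,
\begin{equation}\label{eq:regular}
D_r(u,v)-D_r(u,v+r)=o(r)\qquad\text{as }r\to0\text{ in }2^{-\N}.
\end{equation}
We call a pair $(u,v)$ with $u,v>0$ and $u+v<1$ \emph{regular} if \eqref{eq:regular} holds and both $S'(u)$ and $P'(u+v)$ exist. Almost every pair in this triangle is regular.

\begin{proposition}\label{prop:local}
Let $0<v<L\le1$. Let $u_1,\dots,u_k\in(0,L-v)$ be such that every pair $(u_i,v)$ is regular. Then, as $r\to0$ in $2^{-\N}$,
\begin{equation*}
\limsup\frac{e_L(v,v+r)}{r}\le kl-\sum_{i=1}^ka_i(u_i)*\big(l-p(u_i+v)\big).
\end{equation*}
\end{proposition}
\begin{proof}
Let $g$ be as in \eqref{eq:close}, and put $M=D(f-g)(x)/\delta_v$. Fix $u\in\{u_1,\dots,u_k\}$, put $w=u+v$, and let $r\le\min\{\alpha u,L-w\}$. Define
\begin{equation*}
B=Z(u,v,w),\qquad\xi=\frac{x-x[u]}{\delta_u},\qquad\ell(\zeta)=\frac{f(x[u])-f(x[u])[w]}{\delta_u\delta_v}+M\zeta,
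\end{equation*}
and $Y=\ell(\xi)$. The sequences $\xi$ and $\ell$ are bounded, and $M$ does not depend on $u$. Since $\delta_u^\alpha=O(\delta_r)$, \eqref{eq:close} and Taylor's formula give
\begin{align*}
Df(x[u])&=Dg(x[u])+\delta_v\big(M+O(\delta_r)\big),\\
f(x[u+r])&=g(x[u+r])-g(x[u])+f(x[u])[w]+\delta_u\delta_v\big(Y+O(\delta_r)\big).
\end{align*}
By these formulas and Lemma \ref{lem:Z}(a), the following equivalences hold given $B$, for $0\le\rho\le r$:
\begin{align*}
\xi[\rho]\quad&\text{is equivalent to}\quad x[u+\rho],\\
\ell[r]\quad&\text{is equivalent to}\quad Z(u,v+r,w+r),\\
(\xi[r],Y[\rho])\quad&\text{is equivalent to}\quad Z(u+r,v,w+\rho).
\end{align*}

We verify the hypotheses of Proposition \ref{prop:affine}. Since $w+r\le1$, the data $x[u]$ and $f[1]$ determine $Z(u,v+r,w+r)$. Hence
$$\kappa(\xi[\rho]\mid\ell[r],B)\ge S(u+\rho)-S(u).$$
So (i) holds with any fixed exponent $a'\in[0,a(u))$ once $r$ is small, and it always holds with $a'=0$. Next, by \eqref{eq:regular},
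$$I(\xi[r]:\ell[r]\mid B)=D_r(u,v)-D_r(u,v+r)=o(r).$$
Finally, Lemma \ref{lem:flux} gives
$$\kappa(Y[r]\mid Y[\rho],\xi[r],B)\le P(w+r)-P(w+\rho)=P'(w)(r-\rho)+o(r),$$
uniformly in $\rho$. The left side is also at most $l(r-\rho)$. So (ii) and (iii) hold with $p=p(w)$ and some $\eta=o(r)$.

We do this for each $u=u_i$, with an exponent $a^{(i)}$ in place of $a'$. Fix a sufficiently small $\eps>0$. For each $r$, choose one matrix $R$ which is typical for all $k$ configurations and for \eqref{eq:noinfo}. The datum $Z^*=Z(L-v,v,L)$ determines $B$, $\xi[r]$ and $Y[r]$ in each configuration. Together with $M[r]$ it determines $\ell[r]$, and hence $f[v+r]$. We use the $i$th configuration for the $i$th column of $MR^{-1}$, and obtain
\begin{align*}
e_L(v,v+r)&\le\kappa^R(M[r]\mid Z^*)=\sum_i\kappa^R\big(M^i[r]\mid M^{i+1}[r],\dots,M^k[r],Z^*\big)\\
&\le\Big(kl-\sum_ia^{(i)}_i*\big(l-p(u_i+v)\big)+2kl\eps\Big)r+o(r)/\eps.
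\end{align*}
We divide by $r$ and let $r\to0$, and then let $\eps\to0$. Finally we let $a^{(i)}\uparrow a(u_i)$ whenever $a(u_i)>0$, using that $b*h$ is continuous from the left in $b$.
\end{proof}

\subsection{Summing over the boxes}
It remains to choose a precision $L$ from which $l-p$, read backwards, is Frostman.

\begin{proof}[Proof of Theorem \ref{thm:eff}]
We may assume that $\gamma(s,t)>0$, so that $t$ has the form \eqref{eq:t}. By \eqref{eq:P1}, in order to prove \eqref{eq:target} it is enough to show that $P(1)\ge m+\phi(\sigma,\tau)$. Suppose that this fails. Choose $\mu$ with
\begin{equation}\label{eq:mu}
0<\mu<\phi(\sigma,\tau)\qquad\text{and}\qquad P(1)<m+\mu.
\end{equation}

Put $\Lambda(w)=(m+\mu)w-P(w)$, so that $\Lambda(0)=0<\Lambda(1)$. Let $L$ be the infimum of those $w\in[0,1]$ with $\Lambda(w)\ge\Lambda(1)$. Since $P$ is non-decreasing, $\Lambda(L)\ge\Lambda(1)$. Hence $L>0$, and $\Lambda(w)\le\Lambda(L)$ for all $w\le L$. That is,
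\begin{equation}\label{eq:back}
P(L)-P(L-\zeta)\le(m+\mu)\zeta\qquad(0\le\zeta\le L).
\end{equation}
The integral of $P'$ over an interval is at most the increment of $P$. So $h(\zeta):=l-p(L-\zeta)$ is $q$-Frostman on $[0,L]$, where $q=l-m-\mu$. Note that $q>0$ and $\lceil q\rceil=l-m$. The function $a$ is $s$-Frostman, because $S$ is Lipschitz and $S(u)\ge su$. Define the measurable functions
$$c_i(\zeta)=\operatorname*{ess\,sup}_{0<u<\zeta}\ a_i(u)*h(\zeta-u).$$
By Fubini's theorem they satisfy the hypothesis of Proposition \ref{prop:sums}. Therefore
\begin{equation}\label{eq:c}
\sum_i\int_0^Lc_i\ge\big((j+1)(l-m)-(\mu-\sigma)_+\big)L.
\end{equation}

For almost every $v\in(0,L)$, the pair $(u,v)$ is regular for almost every $u\in(0,L-v)$. For such $v$, we optimize over $u_1,\dots,u_k$ in Proposition \ref{prop:local} and get
$$\limsup\frac{e_L(v,v+r)}{r}\le kl-\sum_ic_i(L-v).$$
Up to an error $O(r)$, the integral $r^{-1}\int_0^{L-r}e_L(v,v+r)\,dv$ is an average of partition sums of mesh at most $r$. So it converges to $\Omega(L)$. Since $e_L(v,v+r)/r$ is bounded, Fatou's lemma and \eqref{eq:c} give
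$$\Omega(L)\le\big((k-j-1)l+(j+1)m+(\mu-\sigma)_+\big)L.$$
Also $P(L)\le(m+\mu)L$, by \eqref{eq:back}. Adding these two bounds, we obtain
$$tL\le T(L)\le\big((k-j-1)l+(j+2)m+\mu+(\mu-\sigma)_+\big)L.$$
By \eqref{eq:t}, this says that $\tau\le\max\{\mu,2\mu-\sigma\}$. Thus $\mu\ge\min\{\tau,\frac{\sigma+\tau}{2}\}$, which contradicts \eqref{eq:mu}.
\end{proof}

\end{document}
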